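\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\dd}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\left[#1\right]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

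\title[The K\"ahler--Ricci Flow on Toric Bundles]{Finite-Time Singularities of the K\"ahler--Ricci Flow on Toric Manifolds and Toric Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K\"ahler--Ricci flow of any torus-invariant metric on a compact toric manifold, in any dimension and any K\"ahler class, develops a Type~I singularity. The same holds for metrics of generalized Calabi type on toric bundles over a product of K\"ahler--Einstein manifolds, and for all torus-invariant metrics on toric bundles over a compact K\"ahler base that is not contracted. We also identify the blow-up limits at the fixed points of the torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The K\"ahler--Ricci flow $\dd_t\omega=-\Ric(\omega)$, first studied by Cao \cite{Cao85}, is the K\"ahler case of Hamilton's Ricci flow \cite{Ham82}. In the program of Song--Tian \cite{ST17}, its finite-time singularities carry out the contractions of the minimal model program. One would like to know when such a contraction is modeled on a smooth space.

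A singularity at time $T$ has Type~I when $(T-t)|\Rm|$ stays bounded. Its parabolic blow-ups are then smooth shrinking solitons \cite{Nab10,EMT11}. Jian--Song \cite{JS26c} recently proved that the \emph{scalar} curvature always obeys the Type~I bound. The full curvature tensor obeys it on surfaces \cite{CHM25,CCHZ26,XZ26}. In higher dimensions it need not, even for highly symmetric flows on group compactifications \cite{LTZ24}.

The higher-dimensional Type~I theorems closest to ours are of three kinds. The first concerns Fano manifolds with $[\omega_0]$ proportional to $c_1$, where Zhu \cite{Zhu07} proved convergence of toric flows to the soliton of Wang--Zhu \cite{WZ04}; see also \cite{Hua17}. The second concerns Fano bundles whose fibers collapse onto a base that survives. Here Jian--Song \cite{JS26a,JS26b} need no symmetry when the fiber is K\"ahler--Einstein, and they announce the extension to fibers carrying a soliton. The third allows birational contractions, but requires the metric to depend on a single radial variable. After the work of Fong \cite{Fon14}, Song \cite{Son15}, Jian--Song--Tian \cite{JST23} and Fong--Tran \cite{FT26a}, Xiao \cite{Xia26} treated Calabi-symmetric metrics on $\BC P^m$-bundles over a product of K\"ahler--Einstein manifolds. Fong--Tran \cite{FT26b} treated the general circle-bundle ansatz and classified its singularity models.

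We remove the restriction to one variable. Let $F$ be any smooth projective toric variety of dimension $m\geq1$, with compact torus $\BT$. Let $\pi:X\to N$ be the $F$-bundle associated with $m$ holomorphic line bundles over a compact K\"ahler manifold $N$, as in Section~\ref{ansatz}. The fixed locus of $\BT$ consists of sections $X_v\cong N$, one for each fixed point $v\in F$. Our main theorem is as follows.

\begin{thm}\label{main}
Let $\omega_0$ be a $\BT$-invariant K\"ahler metric on $X$. The K\"ahler--Ricci flow starting from $\omega_0$ has a finite maximal time $T$, and its singularity is of Type~I in each of the following cases.
\begin{enumerate}
\item[(A)] $N=N_1\times\cdots\times N_r$ is a product of K\"ahler--Einstein manifolds, and $\omega_0$ is of generalized Calabi type \eqref{calabi}.
\item[(B)] $N$ is arbitrary, and $[\omega_0]-2\pi Tc_1(X)$ restricts to a K\"ahler class on every $X_v$.
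\end{enumerate}
In particular, every torus-invariant K\"ahler--Ricci flow on a compact toric manifold develops a Type~I singularity.
\end{thm}

The last assertion is the case where $N$ is a point. The theorem of \cite{Xia26} is case~(A) with $F=\BC P^m$, equal line bundles, and a $U(m)$-invariant potential. The Type~I theorems of \cite{FT26a,FT26b} are also instances of~(A). Theorem~\ref{main} allows divisorial contractions onto singular varieties, flipping contractions, fibrations with singular fibers, and several contractions at once. The class $[\omega_0]$ need not be rational. To our knowledge, it is the first Type~I theorem for birational contractions in arbitrary dimension that goes beyond a one-variable ansatz.

We prove a pointwise estimate. The moment map has image a polytope $P_t=\{L_a\geq0\}$, where the $L_a$ are affine functions with primitive linear parts $\nu_a$. Let $I_v$ index the facets through the vertex $v$, and let $H$ be the Gram matrix of the vector fields generating the action. In case~(A), let $d_k$ be the coefficient of the metric on $N_k$. In case~(B), put $r=1$ and $d_1=1$. Define
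\begin{equation}\label{scale}
G=\sum_a\frac{\nu_a\otimes\nu_a}{L_a},\qquad
\fr=\min\Big\{\max_v\min_{a\notin I_v}L_a,\ d_1,\ldots,d_r\Big\}.
\end{equation}
Thus $G$ is Guillemin's metric \cite{Gui94} on $P_t$, and $\fr$ is the scale below which the moment data look like those of an orthant.

\begin{thm}\label{pointwise}
In cases \textup{(A)} and \textup{(B)} there is a constant $C$ such that, for all $t\in[0,T)$,
\[
C^{-1}G\leq H^{-1}\leq CG,\qquad |\Rm|\leq \frac{C}{\fr},\qquad \fr\geq\frac{T-t}{C}.
\]
\end{thm}

These estimates determine the blow-up limits. Fix $p\in X_v$, and put
\[
I=\{a:\lim_{t\to T}L_a(p,t)=0\},\qquad \cS=\{k:\lim_{t\to T}d_k(p,t)=0\}.
\]
Let $D_a=\{L_a=0\}$. Let $M$ be the part of $X\setminus\bigcup_{a\notin I}D_a$ lying over the slice $\prod_{k\in\cS}N_k$ through $\pi(p)$, and let $l=\sum_{k\notin\cS}\dim N_k$.

\begin{thm}\label{model}
For any $\tau_i\to0$, a subsequence of $(X,\tau_i^{-1}\omega(T-\tau_i),p)$ converges smoothly to the product of flat $\BC^l$ and a complete shrinking gradient K\"ahler--Ricci soliton on $M$ with bounded curvature.
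\end{thm}

\begin{coro}\label{exist}
Let $\Pi=\{y:\langle\nu_a,y\rangle+1\geq0,\ a\in I\}$ be a possibly unbounded Delzant polyhedron with a vertex, each inequality defining a facet. Take $N$, the line bundles, $\lambda_k$ and $q_k$ as in case \textup{(A)} of Section~\ref{ansatz}, and suppose that $\lambda_k+\langle q_k,y\rangle>0$ on $\Pi$ for every $k$. Then the associated bundle over $N$, with fiber the toric manifold of $\Pi$, carries a complete shrinking gradient K\"ahler--Ricci soliton with bounded curvature.
\end{coro}

Special cases of the corollary appear in \cite{FIK03,WZ04,DW11,BCCD24,Cif24}. Wang--Zhu \cite{WZ26} have very recently studied the existence problem on noncompact toric manifolds by a variational method, for the polyhedra they call parabolic Fano. We claim no priority for existence in the cases they cover.

The proofs in \cite{Xia26,FT26a,FT26b} use an equation in one space variable and then exclude a Type~II limit by the rigidity of steady solitons. That reduction is unavailable here, and we estimate the curvature directly. The maximum principle gives $H^{-1}\geq C^{-1}G$. A variant of Calabi's third-order estimate bounds the curvature away from the divisors $D_a$, and Perelman's noncollapsing theorem then bounds the size of the torus orbits from below. This bound sees only the smallest of the $L_a$, whereas up to $m$ different scales may occur at one point. The main new step passes from each scale to the next by averaging the norms of suitable logarithmic forms against the conjugate heat kernel. The result is $H^{-1}\leq CG$, a several-variable form of the bounds on the radial function in \cite[Proposition 10.2]{JST23} and \cite{Xia26}. Finally, we transfer this comparison to holomorphic coordinates and obtain the curvature bound across the divisors. We use neither Ricci vertices nor \cite{JS26c}. The torus symmetry is essential to the argument, and we make no claim about non-invariant metrics.

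Section~\ref{pre} contains the general analytic tools. Section~\ref{ansatz} describes the bundles and proves the first estimates along the flow. Theorems~\ref{main} and~\ref{pointwise} are proved in Section~\ref{proof}, and Theorem~\ref{model} and Corollary~\ref{exist} in Section~\ref{models}.

\section{Preliminaries}\label{pre}

In this section, $\omega(t)$, $0\leq t<T<\infty$, is any K\"ahler--Ricci flow on a compact manifold $X^n$. We write $\Delta=\tr_\omega\ddbar$ and $\Box=\dd_t-\Delta$. The constants $C,c>0$, and those implicit in $O(1)$, depend only on the flow and on fixed background data. We write $f\asymp h$ for $ch\leq f\leq Ch$.

\subsection{Holomorphic Tensors and Heat Averages}

In the Bochner formula for a holomorphic tensor, the Ricci terms cancel against the variation of the metric. Together with the Cauchy--Schwarz inequality, this gives the following standard lemma.

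\begin{lemma}\label{bochner}
A local holomorphic tensor field $s$, independent of $t$, satisfies $\Box|s|^2=-|\nabla s|^2$. If $s$ has values in a holomorphic vector bundle with a fixed Hermitian metric of curvature $\Theta$, then
\[
\Box\log|s|^2\leq|\tr_\omega\Theta|\qquad\text{where }s\neq0.
\]
For an $(n,0)$-form with values in a line bundle, $|\Box\log|s|^2|=|\tr_\omega\Theta|$.
\end{lemma}

Fix a base point $(p,t_0)$. For $0\leq\sigma\leq t_0$, let $\av{f}_\sigma$ be the integral of $f(\cdot,t_0-\sigma)$ against the conjugate heat kernel based at $(p,t_0)$, which is a probability measure. Equivalently, $\av f_\sigma$ is the value at $(p,t_0)$ of the solution of the heat equation that equals $f$ at time $t_0-\sigma$. For smooth $f$,
\begin{equation}\label{duhamel}
\av f_0=f(p,t_0),\qquad \frac{d}{d\sigma}\av f_\sigma=-\av{\Box f}_\sigma.
\end{equation}
If $\Box f=0$, then $|\dd f|$ is a weak subsolution of the heat equation, so
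\begin{equation}\label{heatgrad}
|\dd f|(p,t_0)\leq\av{|\dd f|}_\sigma.
\end{equation}

\subsection{Local Estimates}

The next lemma combines Perelman's noncollapsing theorem \cite[Section 4]{Per02} with the injectivity radius estimate of Cheeger--Gromov--Taylor \cite{CGT82}.

\begin{lemma}\label{inj}
If $R\leq1$ and $|\Rm|\leq R^{-2}$ on the ball $B_{\omega(t)}(p,R)$, then the injectivity radius of $\omega(t)$ at $p$ is at least $cR$.
\end{lemma}

The following estimate needs no control of the metric in the directions of symmetry. It combines Calabi's inequality for the real Monge--Amp\`ere equation \cite{Cal58} with the localization used by Sherman--Weinkove \cite{ShW12}.

\begin{lemma}\label{local}
Let $\chi:X\times[t_0-\sigma,t_0]\to[0,1]$ be smooth, with
\[
\chi(p,t_0)=1,\qquad \chi(\cdot,t_0-\sigma)=0,\qquad |\dd\chi|^2+|\Box\chi|\leq\Lambda/\sigma.
\]
Suppose that near the support of $\chi$ there is a time-independent frame $\{Y_\alpha,V_j\}$ of $T^{1,0}X$, made of commuting holomorphic vector fields, such that:
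\begin{enumerate}
\item the fields $\sqrt{-1}(V_j-\overline V_j)$ are Killing, and $g(V_i,\overline V_j)$ is real;
\item on $\{\chi>0\}$ we have $|Y_\alpha|,|\theta^\alpha|\leq\Lambda$, where $\theta^\alpha$ is the element of the dual coframe corresponding to $Y_\alpha$.
\end{enumerate}
Then $|\Rm|(p,t_0)\leq C(n,\Lambda)/\sigma$.
\end{lemma}

\begin{proof}
Rescale so that $\sigma=1$. The frame is locally a coordinate frame. Regard its Christoffel symbols $\Gamma$ as a symmetric tensor, and set
\[
S=|\Gamma|^2,\quad E=|\nabla\Gamma|^2+|\overline\nabla\Gamma|^2,\quad \Xi=\sum|Y_\alpha|^2,\quad S'=\sum|\nabla Y_\alpha|^2.
\]
Calabi's identity with a flat reference metric (see \cite{ShW12}) and Lemma~\ref{bochner} give
\[
\Box S=-E,\qquad |\overline\nabla\Gamma|=|\Rm|,\qquad \Box\Xi=-S'.
\]
Also $|\dd S|^2\leq2SE$ and $|\dd\Xi|^2\leq\Xi S'$.

Let $V$ be a real linear combination of the $V_j$. By (1), $\dd_V$ and $\dd_{\overline V}$ agree on the coefficients of $g$ and of $\Gamma$. Hence $\Gamma(V,\cdot)$ is self-adjoint, and
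\[
(\nabla_{\overline V}\Gamma-\nabla_V\Gamma)(V,V)=\Gamma(V,\Gamma(V,V)).
\]
Pairing with $V$ gives $|\Gamma(V,V)|^2\leq\sqrt{2E}\,|V|^4$. By (1) and (2), every unit vector has the form $\sum c_\alpha Y_\alpha+V+\sqrt{-1}V'$, where $V,V'$ are real combinations of the $V_j$ and $|c_\alpha|,|V|,|V'|\leq C$. Since $\Gamma(Y_\alpha,\cdot)=\nabla Y_\alpha$, polarization yields $S\leq C\sqrt E+CS'$. Therefore
\[
S^2\leq C(E+SS').
\]

Let $\Lambda_1=n\Lambda^2\geq\Xi$ and $Z_0=(4\Lambda_1+1+\Xi)S$. Then
\begin{align*}
\Box Z_0&\leq-(4\Lambda_1+1)E-SS'+2\sqrt{2\Lambda_1ESS'}\\
&\leq-E-\tfrac12SS'\leq-c(|\Rm|^2+Z_0^2).
\end{align*}
Moreover $\Box\sqrt{1+|\Rm|^2}\leq C|\Rm|^2$. For large $C_1$, the function $Z=\sqrt{1+|\Rm|^2}+C_1Z_0$ thus satisfies $\Box Z\leq-cZ^2+C$. At a maximum of $\chi^2Z$ we have $\chi\,\dd Z=-2Z\,\dd\chi$, and so
\[
0\leq\Box(\chi^2Z)\leq-c\chi^2Z^2+CZ+C.
\]
It follows that $\chi^2Z\leq C$.
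\end{proof}

\section{Ansatz}\label{ansatz}

\subsection{Toric Bundles and Invariant Metrics}

We refer to \cite{CLS11} for toric geometry. Let $\ft=\BR^m$ be the Lie algebra of $\BT$, and let $\nu_a\in\BZ^m$ be the primitive generators of the rays of the fan of $F$. For each fixed point $v$, the vectors $\nu_a$, $a\in I_v$, form a lattice basis.

Let $\mathcal L_1,\ldots,\mathcal L_m$ be Hermitian holomorphic line bundles over $N$. Let $X^\circ$ be the corresponding principal $(\BC^*)^m$-bundle, and set
\[
X=X^\circ\times_{(\BC^*)^m}F.
\]
The complement of $X^\circ$ in $X$ is a union of smooth divisors $D_a$. The open sets $U_v=X\setminus\bigcup_{a\notin I_v}D_a$ cover $X$. Let $\rho:X^\circ\to\ft$ be the map whose components are the logarithms of the squared norms in the $\mathcal L_j$. For $\xi\in\ft$, let $V_\xi$ be the holomorphic generator of the action with $V_\xi\rho=\xi$.

In case~(A), $(N_k^{n_k},\omega_k)$ satisfies $\Ric(\omega_k)=\lambda_k\omega_k$. Each $\mathcal L_j$ is a tensor product of Hermitian line bundles pulled back from the factors, and
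\[
\ddbar\rho=\sum_k\Omega_k,\qquad \Omega_k=q_k\omega_k,\quad q_k\in\ft.
\]
Following \cite{ACGT04}, a K\"ahler metric on $X$ is of \emph{generalized Calabi type} if on $X^\circ$ it has the form
\begin{equation}\label{calabi}
\omega=\sum_ka_k\omega_k+\ddbar\varphi(\rho),\qquad a_k\in\BR,\quad\varphi\in C^\infty(\ft).
\end{equation}
In case~(B), we put $N_1=N$, fix any K\"ahler form $\omega_1$ on it, and write $\Omega_1=\ddbar\rho$.

\subsection{Geometry along the K\"ahler--Ricci Flow}

By uniqueness, the flow remains $\BT$-invariant. The action has fixed points, so it has a moment map $x:X\to\ft^*$, defined by $\iota_{V_\xi}\omega=\sqrt{-1}\,\dbar\langle\xi,x\rangle$. We have $\iota_{V_\xi}\Ric=-\sqrt{-1}\,\dbar\operatorname{div}V_\xi$ and $\operatorname{div}V_\xi=\Delta\langle\xi,x\rangle$. Hence we can normalize $x$ by $\Box x=0$. The form
\[
H(\xi,\eta)=g(V_\xi,\overline V_\eta)=V_\xi\langle\eta,x\rangle
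\]
is real and symmetric, and $|\dd\langle\xi,x\rangle|^2=H(\xi,\xi)$.

On each fiber, $\langle\nu_a,x\rangle$ attains its minimum exactly on $D_a$. Along $D_a$ it is constant in space, and $\operatorname{div}V_{\nu_a}=1$. Thus every fiber has moment polytope $P_t=\{L_a\geq0\}$, where
\[
L_a=\langle\nu_a,x\rangle+b_a-t,\qquad \Box L_a=-1,\qquad \{L_a=0\}=D_a,
\]
for constants $b_a$. The maximum principle gives $0\leq L_a\leq C-t$, so $T<\infty$.

The next proposition contains everything that we need from hypotheses (A) and (B). Its proof in case~(B) follows the horizontal estimates of Fu--Zhang \cite{FZ17}.

\begin{prop}\label{structure}
In both cases the following statements hold.
\begin{enumerate}
\item On $X^\circ$, $\ \omega\asymp\sum_kd_k\omega_k+\sum_{i,j}H_{ij}\sqrt{-1}\,\dd\rho_i\wedge\dbar\rho_j$.
\item $d_k=\sum_ac_{ka}L_a+c_k(t)$, where the $c_{ka}\geq0$ are constants and $c_k$ is affine and positive on $[0,T)$. In particular, $d_k\geq c(T-t)$.
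\item There are index sets $A_k$ such that $L_a\leq Cd_k$ for $a\in A_k$, and $\Omega_k$ takes values in $E_k=\spn\{\nu_a:a\in A_k\}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Case} (A). For a metric \eqref{calabi}, we have $x=D\varphi$ and $H=D^2\varphi$, and (1) is an equality with $d_k=a_k+\langle q_k,x\rangle$. Consequently,
\[
\Ric(\omega)=\sum_k\lambda_k\omega_k-\ddbar\log\Big(\det H\prod_kd_k^{n_k}\Big).
\]
Write the flow as $\omega_0-t\Ric(\omega_0)+\ddbar\phi$, with $\dot\phi=\log(\omega^n/\omega_0^n)$. For potentials induced by $\BT$-invariant functions on $F$, this is a strictly parabolic equation on the compact manifold $F$, to which the $d_k$ contribute first-order terms. By short-time existence on $F$ and uniqueness on $X$, the set of times up to which $\phi$ has this form is open. It is also closed. Hence \eqref{calabi} is preserved, and we may take
\[
a_k(t)=a_k(0)-\lambda_kt,\qquad \dd_t\varphi=\log\Big(\det H\prod_kd_k^{n_k}\Big).
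\]
This normalization gives $\Box x=0$.

The vector $q_k$ lies in some maximal cone of the fan, so $q_k=\sum_{a\in I_v}c_{ka}\nu_a$ with $c_{ka}\geq0$. Then $d_k-\sum_ac_{ka}L_a$ is an affine function of $t$ alone. It equals $d_k|_{X_v}$, which is positive. This proves (2), and (3) holds with $A_k=\{a:c_{ka}>0\}$.

\emph{Case} (B). Since $d_1=1$, (2) is trivial, and (3) holds with $A_1$ the set of all indices. To prove (1), let $\alpha=[\omega_0]-2\pi Tc_1(X)$. The Leray--Hirsch theorem and the formula for the class of a toric metric give
\[
[\omega(t)]=\pi^*\big([\omega(t)]|_{X_v}\big)+2\pi\sum_{a\notin I_v}L_a(X_v,t)[D_a].
\]
Letting $t\to T$, we see that $\alpha$ contains a current $\theta_0+\ddbar\phi_v\geq c\pi^*\omega_1$, where $\theta_0$ is a fixed smooth form. The function $\phi_v$ is smooth except for logarithmic poles along some divisors disjoint from $U_v$. The $U_v$ cover $X$, so a regularized maximum of the $\phi_v$ gives a smooth form $\theta\in\alpha$ with $\theta\geq c\pi^*\omega_1$.

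Put $\widehat\omega_t=(1-t/T)\omega_0+(t/T)\theta$. Write $\omega=\widehat\omega_t+\ddbar\phi$, with $\dot\phi=\log(\omega^n/\mu)$ for a fixed volume form $\mu$. Since $c(T-t)\omega_0\leq\widehat\omega_t\leq C\omega_0$, the maximum principle gives $|\phi|\leq C$. The arithmetic--geometric mean inequality gives
\[
\Box\phi=\dot\phi-n+\tr_\omega\widehat\omega_t\geq\tfrac12\tr_\omega\widehat\omega_t+n\log(T-t)-C.
\]
Let $u=\tr_\omega\pi^*\omega_1\leq C\tr_\omega\widehat\omega_t$. Lemma~\ref{bochner}, applied to $d\pi$, gives $\Box\log u\leq Cu$. For large $C_1$ we obtain
\[
\Box(\log u-C_1\phi)\leq C+C|\log(T-t)|.
\]
The right side is integrable in time, so $\omega\geq c\pi^*\omega_1$.

Let $\mathcal A\to N$ be the Atiyah bundle of $X^\circ$, with a fixed Hermitian metric. Its local sections are invariant holomorphic vector fields on $X^\circ$, and these extend to $X$. Evaluation is therefore a holomorphic map $e:\pi^*\mathcal A\to T^{1,0}X$. By Lemma~\ref{bochner}, $\Box\log|e|^2\leq Cu\leq C$, so $|e|\leq C$. In particular, lifts to $\ker\dd\rho$ of unit vectors on $N$ have bounded length. Together with $\omega\geq c\pi^*\omega_1$, this proves (1).
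\end{proof}

Around any point of $N$, we use coordinates $w_k$ on unit balls in the $N_k$, centered at that point, in which $\omega_k$ is uniformly equivalent to the Euclidean metric. We choose $E_k$-valued potentials $\phi_k(w_k)$ of $\Omega_k$ with uniformly bounded $C^2$ norms. After absorbing pluriharmonic functions into the trivialization, $U_v$ has fiber coordinates $z_a$, $a\in I_v$, such that
\begin{equation}\label{chart}
\rho=\sum_{a\in I_v}\nu_a\log|z_a|^2+\sum_k\phi_k(w_k),\qquad V_{\nu_a}=z_a\dd_{z_a}.
\end{equation}

The function $L_a$ is invariant under rotation of $z_a$, vanishes on $D_a$, and satisfies $\dd_{\bar z_a}L_a=z_ag_{z_a\bar z_a}$. Hence $L_a=|z_a|^2h$, where $h$ is a positive smooth function of $|z_a|^2$ and the other variables. Since $|\dd L_a|^2=z_a\dd_{z_a}L_a$, the function
\[
e_a:=\frac{L_a-|\dd L_a|^2}{L_a^2}=-\Box\log L_a
\]
extends smoothly to $X\times[0,T)$.

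\subsection{Estimates of Metric Components}

We begin with the upper bound for $H$.

\begin{prop}\label{upper}
There is $K>0$ such that $H(\nu_a,\nu_a)=|\dd L_a|^2\leq L_a+KL_a^2$ for all $a$. Equivalently, $e_a\geq-K$.
\end{prop}

\begin{proof}
Choose $K$ so that the inequality holds at $t=0$. Write $L=L_a$ and $\psi(L)=L+KL^2$. The function $Q=|V_{\nu_a}|^2/\psi(L)$ is smooth and equals $1$ on $D_a$. Where $Q>1$, Lemma~\ref{bochner} and the concavity of $\log\psi$ give
\[
\Box\log Q\leq\frac{\psi'}{\psi}+(\log\psi)''|\dd L|^2\leq\frac{\psi'}{\psi}+(\log\psi)''\psi=-\frac{2K^2L}{1+KL}<0.
\]
The maximum principle yields $Q\leq1$.
\end{proof}

Let $\mathcal F$ be the finite collection of all the functions $L_a$ and $d_k$. Propositions~\ref{structure} and~\ref{upper} imply
\begin{equation}\label{basic}
|\dd\ell|^2\leq C\ell\quad(\ell\in\mathcal F),\qquad |dw_k|^2\leq \frac C{d_k},\qquad |\dd_{w_k}|^2\leq Cd_k.
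\end{equation}
For the last bound, note that $\dd\rho(\dd_{w_k})$ is a bounded element of $E_k\otimes\BC$, and that $H\leq Cd_k$ on $E_k$. By the second bound, any fixed $(1,1)$-form on $N_k$ has $\omega$-trace $O(d_k^{-1})$.

From now on, a superscript $0$ denotes the value at the base point $(p,t_0)$. The next lemma says that each $\ell\in\mathcal F$ has size $\ell^0+\sigma$ on average.

\begin{lemma}\label{average}
For $0<\sigma\leq t_0$ and $\ell\in\mathcal F$,
\begin{gather}
\av{(\ell-\ell^0)^2}_\sigma\leq C\sigma(\ell^0+\sigma),\label{var}\\
\av{L_a^{-1/2}}_\sigma\leq C(L_a^0+\sigma)^{-1/2},\qquad \av{d_k^{-1}}_\sigma\leq C(d_k^0+\sigma)^{-1},\label{neg}\\
\av{\,\left|\log\ell-\log(\ell^0+\sigma)\right|\,}_\sigma\leq C.\label{log}
\end{gather}
\end{lemma}

\begin{proof}
Write $L=L_a$. Since $\Box(L+t)=0$, we have $\av L_\sigma=L^0+\sigma$ and
\[
\frac d{d\sigma}\av{(L+t-L^0-t_0)^2}_\sigma=2\av{|\dd L|^2}_\sigma\leq C(L^0+\sigma).
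\]
This gives \eqref{var} for $L_a$, and then for $d_k$ by Proposition~\ref{structure}(2).

For $\mu>0$ and $s=t-t_0+\sigma$, put
\[
\Phi=\frac1{1+\mu s}\exp\Big(-\frac{\mu L}{1+\mu s}\Big).
\]
As a function of $(L,s)$, it satisfies $\Phi_s=\Phi_L+L\Phi_{LL}$ and $\Phi_{LL}\geq0$. By Proposition~\ref{upper},
\[
\Box\Phi\geq-KL^2\Phi_{LL}\geq-\frac K{1+\mu s}.
\]
Using \eqref{duhamel} and $e^{-y}\leq(1+y)^{-1}$, we obtain
\[
\av{e^{-\mu L}}_\sigma\leq\frac1{1+\mu(L^0+\sigma)}+K\int_0^\sigma\frac{ds}{1+\mu s}.
\]
Multiply by $\mu^{-1/2}$ and integrate over $\mu>0$. The result is
\[
\av{L^{-1/2}}_\sigma\leq\sqrt\pi\,(L^0+\sigma)^{-1/2}+2K\sqrt{\pi\sigma}.
\]
As $L^0+\sigma$ is bounded, this is the first inequality in \eqref{neg}.

At time $t_0-\sigma$ we have $d_k\geq c\sigma$, which proves the second inequality when $\sigma\geq d_k^0$. When $\sigma<d_k^0$, the set $\{d_k<d_k^0/2\}$ has measure at most $C\sigma/d_k^0$ by \eqref{var}. Hence $\av{d_k^{-1}}_\sigma\leq C/d_k^0$.

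Finally, \eqref{log} follows from \eqref{var}, \eqref{neg} and $|\log y|\leq y+2y^{-1/2}$.
\end{proof}

We shall also average functions that are singular along the divisors.

\begin{lemma}\label{singular}
Let $p\in X^\circ$. Suppose that $f$ is smooth and bounded above on $X^\circ\times[0,t_0]$, and that $\Box f\leq h$ with $h\geq0$ smooth on $X\times[0,t_0]$. Then, for $0\leq\sigma'\leq\sigma\leq t_0$,
\[
\av f_{\sigma'}\leq\av f_\sigma+\int_0^\sigma\av h_s\,ds.
\]
\end{lemma}

\begin{proof}
The function $f_\delta=f+\delta\sum_a\log L_a$ tends uniformly to $-\infty$ along the divisors, and $\Box f_\delta\leq h+C\delta$. Let $\gamma$ be smooth, convex and constant near $-\infty$, with $0\leq\gamma'\leq1$. Then $\gamma(f_\delta)$ is smooth on $X$ and satisfies the same inequality. Apply \eqref{duhamel}, let $\gamma$ decrease to the identity, and let $\delta\to0$ using \eqref{log}.
\end{proof}

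\section{Proof of Type~I Singularity}\label{proof}

This section proves Theorem~\ref{pointwise}, of which Theorem~\ref{main} is an immediate consequence.

\subsection{Basic Setup}

We first dispose of the lower bound for $\fr$.

\begin{lemma}\label{rlower}
$\fr\geq c(T-t)$.
\end{lemma}

\begin{proof}
The $d_k$ are covered by Proposition~\ref{structure}. Let $x_v(t)$ be the vertices of $P_t$. Write $x\in P_t$ as a convex combination $\sum_v\mu_vx_v(t)$, and put $x'=\sum_v\mu_vx_v(0)$. Each $L_a(x_v(t),t)$ is affine in $t$ and nonnegative on $[0,T)$. Hence $L_a(x,t)\geq(1-t/T)L_a(x',0)$. Since $\max_v\min_{a\notin I_v}L_a(\cdot,0)$ is continuous and positive on $P_0$, the lemma follows.
\end{proof}

Fix a small constant $\epsilon>0$. Given $(p,t_0)$ and $0<\sigma\leq\min\{t_0,\epsilon\min_kd_k^0\}$, take coordinates $w_k$ centered at $\pi(p)$. Let $\cU_\sigma\subset X\times[0,t_0]$ be the set on which all the functions
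\begin{equation}\label{box}
\frac{t_0-t}{\sigma},\qquad \frac{L_a-L_a^0}{\sqrt{\sigma(L_a^0+\sigma)}},\qquad \frac{d_k^0|w_k|^2}{\sigma}
\end{equation}
have absolute value at most $1$. By Proposition~\ref{structure}(2), if $\epsilon$ is small enough, then
\begin{equation}\label{comparable}
\tfrac12\ell^0\leq\ell\leq2\ell^0\ \text{ on }\cU_\sigma,\quad\text{for each }\ell\in\mathcal F\text{ with }\epsilon\ell^0\geq\sigma.
\end{equation}
In particular, this holds for every $d_k$. By \eqref{basic}, each function $h$ in \eqref{box} satisfies $|\dd h|^2+|\Box h|\leq C/\sigma$ on $\cU_\sigma$. Composing these functions with a fixed bump function and taking the product, we obtain a cutoff $\chi$ as in Lemma~\ref{local}, supported in $\cU_\sigma$. We also take $\epsilon$ so small that $\epsilon\ell\leq T/4$ for all $\ell\in\mathcal F$.

For $p\in X^\circ$, we choose indices $a_1,\ldots,a_m$ successively. Put $\ft_0=0$. Let $a_j$ minimize $L_a^0$ among the indices with $\nu_a\notin\ft_{j-1}$, and put $\ft_j=\ft_{j-1}+\BR\nu_{a_j}$. We call $\mathcal B=\{a_1,\ldots,a_m\}$ the \emph{minimal basis} at $(p,t_0)$. It has three elementary properties.
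\begin{enumerate}
\item[(M1)] $L^0_{a_1}\leq\cdots\leq L^0_{a_m}$, and $L_a^0\geq L^0_{a_{j+1}}$ whenever $\nu_a\notin\ft_j$.
\item[(M2)] For $\sigma\geq0$, $\mathcal B$ minimizes $\prod_{a\in\mathcal B'}(L_a^0+\sigma)$ among all $\mathcal B'$ that index a basis of $\ft$.
\item[(M3)] $L_a^0\geq\fr^0$ for $a\notin\mathcal B$.
\end{enumerate}
For (M2), order $\mathcal B'$ by the size of $L_a^0$ and note that one of its first $j$ vectors lies outside $\ft_{j-1}$. For (M3), the set $\{a:L_a^0<\fr^0\}$ lies in some $I_v$. Its vectors are therefore independent, and all of them are selected.

\subsection{Curvature Estimates away from the Divisors}

Put $\varrho=\min_{\ell\in\mathcal F}\ell$.

\begin{prop}\label{interior}
On $X^\circ\times[0,T)$ we have $|\Rm|\leq C/\varrho$. Moreover, if $\xi_1,\ldots,\xi_j\in\BZ^m$ are linearly independent, then
\[
\det\big(H(\xi_i,\xi_{i'})\big)_{i,i'\leq j}\geq c\varrho^j.
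\]
\end{prop}

\begin{proof}
For the first assertion we may assume $t_0\geq T/4$. Take $\sigma=\epsilon\varrho^0$. By \eqref{comparable}, $\cU_\sigma$ does not meet the divisors. Apply Lemma~\ref{local} to the frame consisting of the coordinate fields $(d_k^0)^{-1/2}\dd_{w_k}$, as the $Y_\alpha$, and $m$ generators $V_\xi$ of the action. Hypothesis (2) of that lemma follows from \eqref{basic}.

By \eqref{basic}, $\sqrt\varrho$ is uniformly Lipschitz. For small $c$, the ball of radius $c\sqrt{\varrho^0}$ about $p$ therefore lies in $X^\circ$, and $|\Rm|\leq C/\varrho^0$ there. This ball also lies over our coordinate chart $B\subset N$, because $\omega\geq c\sum_kd_k\omega_k$. By Lemma~\ref{inj}, a smaller ball of comparable radius is contractible.

For $\xi\in\BZ^m\setminus\{0\}$, the orbit of $p$ under the circle generated by $\xi$ is a loop of length at most $C\sqrt{H(\xi,\xi)}$. It is not contractible in $X^\circ|_B\cong B\times(\BC^*)^m$, so it must leave the smaller ball. Thus $H(\xi,\xi)\geq c\varrho$. The determinant bound is now Minkowski's convex body theorem for the lattice generated by the $\xi_i$.
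\end{proof}

\subsection{Comparison with the Guillemin Metric}

We now pass through the scales $L^0_{a_1},\ldots,L^0_{a_m}$ one at a time.

\begin{prop}\label{guillemin}
$H^{-1}\asymp G$ on $X^\circ\times[0,T)$.
\end{prop}

\begin{proof}
Proposition~\ref{upper} gives $\tr(HG)\leq C$, so it suffices to show that $\det H\det G\geq c$. For $t_0\leq T/2$ this follows from compactness. Indeed, on $U_v$ both $\det H$ and $1/\det G$ are positive continuous multiples of $\prod_{a\in I_v}|z_a|^2$.

Let $t_0\geq T/2$ and $p\in X^\circ$, and take the minimal basis at $(p,t_0)$. Since $\det G\geq c\prod_jL_{a_j}^{-1}$, our goal is
\begin{equation}\label{goal}
\det H(p,t_0)\geq c\prod_{j=1}^mL^0_{a_j}.
\end{equation}
Put $\sigma_0=0$ and $h_0=0$. For $1\leq j\leq m$, put
\[
\sigma_j=\epsilon L^0_{a_j},\qquad h_j=\log\det\big(H(\nu_{a_i},\nu_{a_{i'}})\big)_{i,i'\leq j}.
\]
Proposition~\ref{interior}, Hadamard's inequality and Proposition~\ref{upper} give
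\[
j\log\varrho-C\leq h_j\leq\sum_{i\leq j}\log L_{a_i}+C.
\]
By \eqref{log}, it follows that
\begin{equation}\label{hj}
\av{h_j}_\sigma=j\log\sigma+O(1)\qquad\text{for }j\geq1\text{ and }\sigma_j\leq\sigma\leq t_0.
\end{equation}

We claim that, for $0\leq j<m$,
\begin{equation}\label{step}
\av{h_j-h_m}_{\sigma_j}\leq\av{h_j-h_m}_{\sigma_{j+1}}+C.
\end{equation}
Let $\beta_1,\ldots,\beta_m$ be the basis dual to $\nu_{a_1},\ldots,\nu_{a_m}$, and let $\cS_j=\{k:E_k\not\subset\ft_j\}$. Let $\eta_k$ be the tautological $(n_k,0)$-form on $N_k$ with values in $K_{N_k}^{-1}$, and give this line bundle the metric induced by $\omega_k$. Define
\[
\alpha_j=\dd\langle\beta_{j+1},\rho\rangle\wedge\cdots\wedge\dd\langle\beta_m,\rho\rangle\wedge\bigwedge_{k\in\cS_j}\eta_k.
\]
In the chart \eqref{chart}, for $i>j$,
\[
\dd\langle\beta_i,\rho\rangle=\sum_{a\in I_v}\langle\beta_i,\nu_a\rangle\frac{dz_a}{z_a}+\sum_{k\in\cS_j}\dd\langle\beta_i,\phi_k\rangle.
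\]
The last sum disappears in the wedge product. Thus $\alpha_j$ is holomorphic and nonzero on $X^\circ$. Its poles are at most simple, and they lie only on the $D_a$ with $\nu_a\notin\ft_j$. The function
\[
f=\log|\alpha_j|^2+\sum_{\nu_a\notin\ft_j}\log L_a
\]
is therefore bounded above on $X^\circ\times[0,t_0]$. Lemma~\ref{bochner} and Proposition~\ref{upper} give
\[
\Box f\leq C+C\sum_{k\in\cS_j}d_k^{-1}.
\]
By Proposition~\ref{structure}(1) and Jacobi's formula for the minors of an inverse matrix,
\[
f=h_j-h_m+\sum_{\nu_a\notin\ft_j}\log L_a-\sum_{k\in\cS_j}n_k\log d_k+O(1).
\]

Every $L_a$ and $d_k$ in this formula is at least $c\sigma_{j+1}$ at $(p,t_0)$. For $L_a$, this is (M1). For $k\in\cS_j$, there is $a\in A_k$ with $\nu_a\notin\ft_j$, and $d_k\geq cL_a$. By \eqref{log}, the averages of their logarithms at $\sigma_j$ and at $\sigma_{j+1}$ differ by $O(1)$. By \eqref{neg}, $\int_0^{\sigma_{j+1}}\av{d_k^{-1}}_s\,ds\leq C$ for $k\in\cS_j$. Lemma~\ref{singular} now gives \eqref{step}.

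Combining \eqref{hj} and \eqref{step}, we obtain
\begin{align*}
\av{h_m}_{\sigma_0}&\geq\av{h_m}_{\sigma_1}-C,\\
\av{h_m}_{\sigma_j}&\geq\av{h_m}_{\sigma_{j+1}}+j\log\frac{\sigma_j}{\sigma_{j+1}}-C\qquad(1\leq j<m),\\
\av{h_m}_{\sigma_m}&\geq m\log\sigma_m-C.
\end{align*}
The sum of these inequalities is $h_m(p,t_0)\geq\sum_{j=1}^m\log\sigma_j-C$, which proves \eqref{goal}.
\end{proof}

The comparison bounds distances modulo the torus. Let $\delta_k(p,q)$ be the $\omega_k$-distance between the projections of $p$ and $q$ to $N_k$.

\begin{coro}\label{distance}
At every time,
\[
\dist(p,\BT q)\leq C\sum_k\sqrt{d_k(p)}\,\delta_k(p,q)+C\sum_a\Big|\sqrt{L_a(p)}-\sqrt{L_a(q)}\Big|.
\]
\end{coro}

\begin{proof}
By continuity we may take $p,q\in X^\circ$. Lift a minimizing geodesic from $\pi(p)$ to $\pi(q)$ orthogonally to the fibers. The gradient of $x$ is vertical, so $x$ and the $d_k$ are constant along the lift. Proposition~\ref{structure}(1) bounds its length by the first sum.

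On a fiber, the quotient metric is a constant multiple of $H^{-1}\leq CG$. The $G$-length of the segment from $x(p)$ to $x(q)$ is at most $\sum_a\int|dL_a|/\sqrt{L_a}$, and each $L_a$ is monotone along the segment. This gives the second sum.
\end{proof}

\subsection{Curvature Estimates near the Divisors}

The relation between $L_a$ and $|z_a|^2$ is recorded by the $\ft$-valued function
\[
\Psi=\rho-\sum_a\nu_a\log L_a.
\]
By \eqref{chart}, it is smooth on $X\times[0,T)$. We first show that it is close to a solution of the heat equation.

\begin{lemma}\label{caloric}
If $0<\sigma\leq\min\{t_0,\fr^0\}$, then $|\Psi(p,t_0)-\av\Psi_\sigma|\leq C$. Moreover, $\av{|\dd\Psi|}_\sigma\leq C\sigma^{-1/2}$ for every base point and every $0<\sigma\leq t_0$.
\end{lemma}

\begin{proof}
Propositions~\ref{structure}, \ref{upper} and~\ref{guillemin} give $|\dd\Psi|\leq C\sum_aL_a^{-1/2}$. The second assertion therefore follows from \eqref{neg}.

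For the first, we may assume by continuity that $p\in X^\circ$. We have
\[
\Box\Psi=\sum_a\nu_ae_a+O\Big(\sum_kd_k^{-1}\Big),\qquad \int_0^\sigma\av{d_k^{-1}}_s\,ds\leq C.
\]
Since $e_a\geq-K$, it is enough to bound $\int_0^\sigma\av{\sum_ae_a}_s\,ds$ from above.

The form $\alpha=\dd\rho_1\wedge\cdots\wedge\dd\rho_m\wedge\bigwedge_k\eta_k$ is a meromorphic section of $K_X\otimes\pi^*K_N^{-1}$. It has no zeros, and it has a simple pole along each $D_a$. Hence $W=-\log|\alpha|^2-\sum_a\log L_a$ is smooth on $X$. By Lemma~\ref{bochner} and Proposition~\ref{structure},
\begin{align*}
\Box W&=\sum_ae_a+O\Big(\sum_kd_k^{-1}\Big),\\
W&=\log\det H+\sum_kn_k\log d_k-\sum_a\log L_a+O(1).
\end{align*}
By \eqref{duhamel}, it remains to prove that $W(p,t_0)-\av W_\sigma\leq C$.

Let $\mathcal B$ be the minimal basis at $(p,t_0)$. Hadamard's inequality gives
\[
W(p,t_0)\leq\sum_kn_k\log d_k^0-\sum_{a\notin\mathcal B}\log L_a^0+C.
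\]
The Cauchy--Binet formula, (M2) and \eqref{log} give
\[
\av{\log\det G}_\sigma\leq-\sum_{a\in\mathcal B}\log(L_a^0+\sigma)+C.
\]
Using Proposition~\ref{guillemin} and \eqref{log} again, we find
\[
\av W_\sigma\geq\sum_kn_k\log(d_k^0+\sigma)-\sum_{a\notin\mathcal B}\log(L_a^0+\sigma)-C.
\]
By (M3), $L_a^0\geq\sigma$ for $a\notin\mathcal B$. The required bound follows by subtraction.
\end{proof}

\begin{lemma}\label{osc}
If $t_0\geq T/2$ and $\sigma=\epsilon\fr^0$, then the oscillation of $\Psi$ on $\cU_\sigma$ is at most $C$.
\end{lemma}

\begin{proof}
Let $f$ solve the heat equation with $f=\Psi$ at time $t_0-2\sigma$. It is $\BT$-invariant. By \eqref{comparable}, $\fr\geq\fr^0/2\geq2\sigma$ on $\cU_\sigma$. Lemma~\ref{caloric} therefore gives $|\Psi-f|\leq C$ there. At time $t_1=t_0-\sigma$, the same lemma and \eqref{heatgrad} give $|\dd f|\leq C\sigma^{-1/2}$ on all of $X$.

Since $P_{t_0}\subset P_{t_1}$, there is a point $p_1$ in the fiber of $p$ with $x(p_1,t_1)=x(p,t_0)$. At $(p_1,t_1)$ we have $L_a=L_a^0+\sigma$ and $d_k\leq Cd_k^0$. By Corollary~\ref{distance}, at time $t_1$,
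\begin{equation}\label{lip}
|f-f(p_1,t_1)|\leq C\sum_k\sqrt{\frac{d_k^0}{\sigma}}\,\delta_k(p,\cdot)+C\sum_a\frac{|L_a-L_a^0-\sigma|}{\sqrt{\sigma(L_a^0+\sigma)}}.
\end{equation}

Fix $(p',t')\in\cU_\sigma$, and average \eqref{lip} against the conjugate heat kernel based at $(p',t')$. The second sum has bounded average, by \eqref{var} and the definition of $\cU_\sigma$. For the first, choose a function $\psi_k\asymp\delta_k(p,\cdot)^2$ on $N_k$ with uniformly bounded $C^2$ norm. Then $|\Box\psi_k|\leq C/d_k$ and $\psi_k(p')\leq C\sigma/d_k^0$. By \eqref{duhamel}, \eqref{neg} and \eqref{comparable}, the average of $\psi_k$ is at most $C\sigma/d_k^0$. Hence the first sum also has bounded average, and $|f(p',t')-f(p_1,t_1)|\leq C$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{pointwise} and~\ref{main}]
In view of Lemma~\ref{rlower} and Proposition~\ref{guillemin}, only the curvature bound remains. We may assume $t_0\geq T/2$. Let $\sigma=\epsilon\fr^0$, and choose $v$ so that
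\[
J:=\{a:L_a^0<\fr^0\}\subset I_v.
\]
On $\cU_\sigma$ we have $L_a\asymp L_a^0\geq\fr^0$ for $a\notin J$, and $L_a\leq C\fr^0$ for $a\in J$. In particular, $\cU_\sigma$ lies in the chart \eqref{chart}, and $z_a\neq0$ there for $a\in I_v\setminus J$.

Let $\{\beta_a\}_{a\in I_v}$ be dual to $\{\nu_a\}_{a\in I_v}$. Then
\[
\log\frac{|z_a|^2}{L_a}=\langle\beta_a,\Psi\rangle+\sum_{b\notin I_v}\langle\beta_a,\nu_b\rangle\log L_b-\sum_k\langle\beta_a,\phi_k\rangle.
\]
By Lemma~\ref{osc}, there are numbers $\kappa_a>0$ such that $|z_a|^2\asymp\kappa_a^2L_a$ on $\cU_\sigma$. For $a\in J$, Proposition~\ref{upper} gives
\begin{equation}\label{vector}
|\kappa_a\dd_{z_a}|^2=\frac{\kappa_a^2H(\nu_a,\nu_a)}{|z_a|^2}\leq C.
\end{equation}
Since $dz_a=z_a\,\dd\langle\beta_a,\rho-\sum_k\phi_k\rangle$, Proposition~\ref{guillemin} and \eqref{basic} give
\begin{equation}\label{covector}
|\kappa_a^{-1}dz_a|^2\leq CL_a\Big(\frac1{L_a}+\sum_{b\notin I_v}\frac1{L_b}+\sum_k\frac1{d_k}\Big)\leq C.
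\end{equation}
Both bounds extend across the divisors by continuity.

Now apply Lemma~\ref{local}. As the $Y_\alpha$, take $(d_k^0)^{-1/2}\dd_{w_k}$ and $\kappa_a\dd_{z_a}$ for $a\in J$. As the $V_j$, take $z_a\dd_{z_a}$ for $a\in I_v\setminus J$. These fields form a commuting frame, and the hypotheses follow from \eqref{basic}, \eqref{vector} and \eqref{covector}. We conclude that
\[
|\Rm|(p,t_0)\leq\frac C{\fr(p,t_0)}\leq\frac C{T-t_0}.\qedhere
\]
\end{proof}

\section{Singularity Models}\label{models}

\subsection{Blow-up Limits at Fixed Points}

We use the theorem of Naber \cite{Nab10} (see also \cite{EMT11}): the parabolic rescalings $\tau_i^{-1}\omega(T+\tau_is)$ of a compact Type~I flow, based at any one point, subconverge smoothly to the self-similar flow of a complete shrinking gradient soliton with bounded curvature. In our setting the limit $X_\infty$ is K\"ahler, and it remains to identify it.

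\begin{proof}[Proof of Theorem~\ref{model}]
Translate $x$ so that $x(p,t)\to0$ as $t\to T$, and write $\tau=T-t$. Then $L_a=\langle\nu_a,x\rangle+\tau$ for $a\in I$. The fan of $F$ refines the normal fan of the limiting polytope $P_T$. The cones with all rays in $I$ subdivide the normal cone of $P_T$ at $0$, which is convex and $m$-dimensional. Each of them is therefore a face of a maximal cone with $I_{v'}\subset I$.

At time $t$, consider
\[
K_R=\{|x|\leq R\tau,\ |w_k|^2\leq R\tau\text{ for }k\notin\cS\}.
\]
For $t$ near $T$, on this set $L_a\asymp1$ for $a\notin I$ and $d_k\asymp1$ for $k\notin\cS$. The other elements of $\mathcal F$ are at most $C_R\tau$. Since $p$ is fixed by $\BT$, Corollary~\ref{distance} shows that $K_R\subset B(p,C_R\sqrt\tau)$. Conversely, \eqref{basic} shows that $B(p,R\sqrt\tau)\subset K_{C_R}$.

By Lemmas~\ref{rlower} and~\ref{caloric} and by \eqref{heatgrad}, $\Psi(\cdot,t)$ is within a bounded distance of a function with gradient at most $C\tau^{-1/2}$. Hence there is $b(t)\in\ft$ such that
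\begin{equation}\label{gauge}
\rho-b(t)=\sum_{a\in I}\nu_a\log\frac{L_a}{\tau}+O_R(1)\qquad\text{on }K_R.
\end{equation}
Define an injective holomorphic map $\Phi_t$ from a neighborhood of $K_R$ to $M\times\BC^l$, independent of $R$, as follows. Trivialize the bundle in the directions $k\notin\cS$, dilate the corresponding $w_k$ by $\tau^{-1/2}$, and act by $e^{-b(t)/2}\in(\BC^*)^m$.

At each point of $K_R$, Lemma~\ref{rlower} and the first paragraph provide $v'$ with $I_{v'}\subset I$ and $L_a\geq c\tau$ for $a\notin I_{v'}$. By \eqref{gauge}, the coordinates of the image point in the chart of $v'$ satisfy $|z_a|^2\asymp L_a/\tau$, with constants depending on $R$. Thus $\Phi_t(K_R)$ stays in a fixed compact set. The computations \eqref{vector} and \eqref{covector}, together with \eqref{basic}, show that $d\Phi_t$ and its inverse are bounded on $K_R$ with respect to $\tau^{-1}\omega(t)$ and a fixed metric on the target.

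After passing to a subsequence, these maps converge to a local biholomorphism $\Phi:X_\infty\to M\times\BC^l$. It is injective, being a local biholomorphism that is a limit of injective maps. By Proposition~\ref{upper},
\[
|V_\xi|^2\leq C|\xi|^2\sum_{a\in I_v}L_a\leq C|\xi|^2\big(\tau+\dist(p,\cdot)^2\big).
\]
The fields $\Phi^*V_\xi$ therefore grow at most linearly on $X_\infty$, and so they are complete. Hence the image of $\Phi$ is open and $(\BC^*)^m$-invariant. It contains each fixed point of $M\times\BC^l$, because the preimages of that point under $\Phi_t$ stay in one $K_R$. By the first paragraph, every orbit has a fixed point in its closure. Thus $\Phi$ is surjective.

It remains to prove the metric splitting. Let $u$ be the real or imaginary part of a $\BC^l$-component of $\Phi$. It solves the heat equation on the limit flow. By \eqref{basic}, its gradient is bounded uniformly for all $s<0$. Normalize the soliton by $\Ric+\nabla^2f=\frac12g$. In self-similar variables, $u$ becomes a solution of $\dd_\vartheta u=\Delta_fu$ for $\vartheta\in\BR$, with $|\nabla u|\leq Ce^{-\vartheta/2}$.

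The operator $-\Delta_f$ has discrete spectrum in $L^2(e^{-f})$. Its nonzero eigenvalues are at least $\frac12$, and eigenfunctions with eigenvalue $\frac12$ have parallel gradient \cite{CZ17}. Expanding $u$ in eigenfunctions and letting $\vartheta\to-\infty$, we see that only the eigenvalues $0$ and $\frac12$ occur. Hence $du$ is parallel. It follows that $X_\infty$ is the product of flat $\BC^l$ and $\Phi^{-1}(M\times\{0\})$.
\end{proof}

\subsection{Existence of Shrinking Solitons}

To prove Corollary~\ref{exist}, we realize $\Pi$ as the local model of a compact flow.

\begin{lemma}\label{compactify}
There are a smooth projective toric variety $F$, whose fan contains the normal fan $\Sigma_\Pi$ of $\Pi$, and numbers $T>0$ and $b_a'\geq0$ with the following properties. We have $b'_a=0$ exactly when $a\in I$, and for $0<\tau\leq T$ the polytope
\[
\{x:\langle\nu_a,x\rangle+b_a'+\tau\geq0\text{ for all }a\}
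\]
has the fan of $F$ as its normal fan.
\end{lemma}

\begin{proof}
If $\Pi$ is bounded there is nothing to prove. Otherwise, divide $\ft$ by the largest linear subspace in the support of $\Sigma_\Pi$. Let $\varsigma$ be the image of this support, a strictly convex cone of full dimension.

Call a complete projective fan in the quotient \emph{adapted} if it contains $\varsigma$ and each of its cones has the form $\gamma+\cone(u_1,\ldots,u_j)$. Here $\gamma$ is a face of $\varsigma$, and the $u_i$ are primitive vectors outside $\varsigma$ that are independent modulo $\spn\gamma$. One such fan is obtained by joining the proper faces of $\varsigma$ to a ray opposite to an interior lattice point. The \emph{multiplicity} of a cone is the index, in its saturation, of the lattice generated by the $u_i$ and the lattice points of $\spn\gamma$.

We modify the usual toric resolution algorithm to make all multiplicities equal to one. Among the cones of multiplicity greater than one, choose one with $\dim\gamma$ maximal and, subject to this, with maximal multiplicity. It contains a primitive vector
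\[
u=\sum_ic_iu_i+u',
\]
where $0\leq c_i<1$, the $c_i$ are not all zero, and $u'$ lies in the relative interior of $\gamma$. Every cone containing $u$ has multiplicity greater than one, so by maximality it involves the same face $\gamma$. The star subdivision at $u$ is again adapted. Each new cone involves either a proper face of $\gamma$, or $\gamma$ itself with a multiplicity smaller than the chosen one. Hence the process terminates, at an adapted fan $\Sigma'$.

Lift the generators $u_i$ of $\Sigma'$ to vectors $\widetilde u_i\in\BZ^m$. Consider the cones $\kappa+\cone(\widetilde u_1,\ldots,\widetilde u_j)$, where $\gamma+\cone(u_1,\ldots,u_j)\in\Sigma'$ and $\kappa\in\Sigma_\Pi$ projects into $\gamma$. They form a smooth complete fan $\Sigma\supset\Sigma_\Pi$.

Let $\psi_1$ be linear on the cones of $\Sigma$ and equal to $-1$ on all primitive ray generators. Over a cone of $\Sigma'$, it is the sum of the support function of $\Pi$ and a linear function on the complementary summand. It is therefore strictly concave there with respect to $\Sigma$. Let $\psi_0$ be the pullback of a strictly concave support function for $\Sigma'$ that vanishes on $\varsigma$. Then $\psi_0+\tau\psi_1$ is strictly concave with respect to $\Sigma$ for all small $\tau>0$. Take $b'_a=-\psi_0(\nu_a)$.
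\end{proof}

\begin{proof}[Proof of Corollary~\ref{exist}]
If $N$ is a point and $\Pi$ has only one vertex, the Gaussian soliton on $\BC^m$ suffices. Otherwise, take $F$ and $T$ from Lemma~\ref{compactify}, and let $P_t$ be its polytope for $\tau=T-t$. Since $P_t\subset(T-t)\Pi$, the functions
\[
d_k=\lambda_k(T-t)+\langle q_k,x\rangle
\]
are positive on $P_t$ for $t<T$. Guillemin's potential for $P_0$, with $a_k=\lambda_kT$, therefore defines a K\"ahler metric \eqref{calabi} on the associated $F$-bundle; see \cite{ACGT04}.

By Section~\ref{ansatz}, its flow has moment polytopes $P_t$ and base coefficients $d_k$. The function $\fr$ is bounded below on compact subintervals of $[0,T)$, so Theorem~\ref{pointwise} excludes a singularity before $T$. At time $T$, two vertices merge or some $d_k$ vanishes, so $T$ is the maximal time. Choose $p\in X_v$ with $I_v\subset I$. In Theorem~\ref{model}, the index set is then the given $I$, the set $\cS$ contains every $k$, and $M$ is the required bundle.
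\end{proof}

\end{document}
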